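\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfp}{\mathsf p}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{\textbf{\Large Fermi curves and trapped modes of photonic crystals\\ with arbitrary cross section}}
\author{Claude}
\date{Autonomous unpublished manuscript}
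\maketitle

\begin{abstract}
We ask whether a local defect in a two-dimensional photonic crystal can trap light at a frequency inside a band of the same polarization. We show that it cannot, whatever the geometry and the contrast. More generally, we prove the sharp Rellich uniqueness theorem for all real periodic elliptic operators of divergence type in the plane with bounded measurable coefficients. The main step settles the irreducibility conjecture for this class: the complex Fermi curve is irreducible at every real energy that is not the endpoint of a band. When the leading coefficient jumps, this curve need not approach that of a homogeneous medium, so perturbation theory is not available. We replace it by an oscillation theorem: every sufficiently large decay vector carries at most two independent Bloch waves. The proofs use quasiconformal maps, nodal sets and amoebas.
\end{abstract}

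\section{Introduction}

\subsection{Motivation}

A main reason to want a band gap in a photonic crystal is that a local defect can then trap light \cite{JJWM,K01}. Holzmann and Lotoreichik \cite{HL} showed how to arrange thin rods so that transverse magnetic (TM) waves have gaps at prescribed frequencies, while the bands of transverse electric (TE) waves overlap throughout a given range. The interest of such constructions rests on the belief that the gap is indispensable, because inside a band light should leak out of every cavity. To our knowledge this belief has not been justified for actual crystals, whose permittivity jumps at the surfaces of the rods. This paper is devoted to the resulting question:
\begin{center}
\emph{Can a bounded defect of a two-dimensional photonic crystal trap a wave\\ whose frequency lies inside a band of the same polarization?}
\end{center}

For a homogeneous medium the answer is no, by Rellich's theorem. For periodic media the question is not a formality. Such modes exist on some periodic graphs \cite{Sh}, and in planar crystals they have been found numerically at isolated frequencies where two bands touch \cite{VBCR}. We prove that inside a band the answer is always no. The cross section of the crystal may be any periodic measurable set, and the materials may be anisotropic.

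\subsection{Maxwell's equations and Fermi curves}

Consider a lossless non-magnetic medium with permittivity $\varepsilon(x_1,x_2)$. For fields of frequency $\omega$ that do not depend on $x_3$, Maxwell's system splits into
\[
-\Delta E_3=\lambda\varepsilon E_3\quad\text{(TM)},\qquad
-\dv(\varepsilon^{-1}\nabla H_3)=\lambda H_3\quad\text{(TE)},\qquad \lambda=(\omega/c)^2 .
\]
For each equation, the Floquet multipliers of all Bloch waves, propagating or evanescent, form the \emph{complex Fermi curve}. Kuchment and Vainberg \cite{KV} discovered that, for Schr\"odinger operators, irreducibility of the Fermi variety excludes defect eigenvalues inside the bands. Irreducibility of the Fermi varieties at all but exceptional energies, and of the Bloch variety, are long-standing conjectures; see \cite{K16,K23}.

For discrete operators these are algebraic questions and much is known \cite{GKT,LS,L22}. For continuum Schr\"odinger operators in the plane, the Fermi curve is asymptotic to that of the Laplacian and has been described in detail \cite{Kr,FKT}. Irreducibility of the Bloch variety of a Schr\"odinger operator was proved in the plane in \cite{KT}, and a recent preprint treats all dimensions \cite{L26}. Filonov and Kachkovskiy \cite{FK} showed that band edges in the plane are attained at finitely many points if the leading coefficient is of class $C^2$. For generic potentials see \cite{TY}.

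In the continuum these results concern Schr\"odinger operators, or operators that can be transformed into them. The transformation differentiates the leading coefficient, so it does not apply to the TE equation when $\varepsilon$ jumps. The obstruction is genuine. For alternating layers of thickness $1/2$, the TE equation at $\lambda=0$ has a solution $e^{\zeta\cdot x}\sfp(x_1)$ with $1$-periodic $\sfp\neq0$ exactly when
\[
\sinh^2\frac{\zeta_1}2+\frac{(\varepsilon_1+\varepsilon_2)^2}{4\varepsilon_1\varepsilon_2}\,\sin^2\frac{\zeta_2}2=0 .
\]
This relation is periodic in $\re\zeta_2$. For $\varepsilon_1\ne\varepsilon_2$ it does not approach the relation of a homogeneous medium at infinity.

\subsection{Notations and statement of the main results}

We identify $\R^2$ with $\C$ and write $B_r(x)$ for open discs. Let $\Lambda=\Z\sfa_1+\Z\sfa_2$ be a lattice with period cell $Q$. Let $A$ be a real symmetric matrix function, and let $V$ and $\rho$ be real functions. All three are assumed to be $\Lambda$-periodic, measurable and bounded, with $A$ and $\rho$ uniformly positive. We consider the self-adjoint operator
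\[
\mathsf H=\rho^{-1}(-\dv A\nabla+V)\quad\text{in }L^2(\R^2,\rho\,dx),
\]
defined by its form, and the weak solutions $u\in H^1_{\rm loc}$ of
\begin{equation}\label{eq:main}
Lu:=-\dv(A\nabla u)+(V-\lambda\rho)u=0 .
\end{equation}
Both polarizations are special cases.

Let $\C^*=\C\setminus\{0\}$, and let $\T^2\subset(\C^*)^2$ be the unit torus. For $z\in(\C^*)^2$ let $\cB_\lambda(z)$ be the space of \emph{Bloch waves} with multiplier $z$, that is, solutions with $u(x+\sfa_j)=z_ju(x)$ for $j=1,2$. The Fermi curve is
\[
\cF_\lambda:=\{z\in(\C^*)^2:\cB_\lambda(z)\ne\{0\}\}.
\]
Define $\Log z=\tau\in\R^2$ by $\tau\cdot\sfa_j=\log|z_j|$. A Bloch wave with multiplier $z$ then has size $e^{\tau\cdot x}$.

The band functions $\lambda_1(k)\le\lambda_2(k)\le\dots$ are defined for real $k$ modulo the dual lattice. We identify $k$ with $(e^{ik\cdot\sfa_1},e^{ik\cdot\sfa_2})\in\T^2$. The ranges of the band functions are the \emph{bands}, and
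\[
S_\lambda:=\cF_\lambda\cap\T^2=\{k:\lambda_j(k)=\lambda\text{ for some }j\}
\]
is the \emph{isofrequency contour}. If $\lambda$ is an interior point of some band, then $S_\lambda$ is infinite, because a finite set cannot disconnect the torus.

The first result is the oscillation theorem on which the others depend.

\begin{thm}\label{thm:two}
Let $\lambda\in\R$.
\begin{enumerate}
\item[\rm(i)] There is $R>0$, depending only on $\Lambda$, $A$ and an upper bound for $\|V-\lambda\rho\|_\infty$, such that
\[
\sum_{\Log z=\tau}\dim\cB_\lambda(z)\le2\qquad\text{whenever }|\tau|>R .
\]
\item[\rm(ii)] Every connected component of $\R^2\setminus\Log\cF_\lambda$ is bounded.
\end{enumerate}
\end{thm}

Real algebraic curves on which $\Log$ is at most two-to-one are known as Harnack curves \cite{MR}. Spectral curves of planar dimer models with positive weights have this property \cite{KOS}. Theorem~\ref{thm:two} says that it holds near infinity at every real energy, although $L$ need not be positive.

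\begin{thm}\label{thm:irr}
For every $\lambda\in\R$ the set $\cF_\lambda$ is a complex curve, and one of the following holds.
\begin{enumerate}
\item[\rm(a)] $\cF_\lambda$ is irreducible.
\item[\rm(b)] $\cF_\lambda$ has exactly two irreducible components, which are complex conjugate, and $S_\lambda$ is finite and nonempty.
\end{enumerate}
In particular, $\cF_\lambda$ is irreducible if $\lambda$ lies outside the spectrum or in the interior of some band. The Bloch variety $\{(z,\lambda)\in(\C^*)^2\times\C:z\in\cF_\lambda\}$ is irreducible.
\end{thm}

\begin{thm}\label{thm:contour}
Let $\lambda\in\R$. For all but finitely many $k\in S_\lambda$, exactly one band function $\lambda_j$ takes the value $\lambda$ at $k$, the group velocity $\nabla\lambda_j(k)$ is nonzero, and $S_\lambda$ has nonzero curvature at $k$. In particular, every band function attains its maximum and its minimum at finitely many points.
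\end{thm}

The last theorem answers the question posed above.

\begin{thm}\label{thm:rellich}
Let $\lambda$ be an interior point of some band. If $u$ solves \eqref{eq:main} for $|x|>T_0$ and
\begin{equation}\label{eq:small}
\int_{T_0<|x|<T}|u|^2\,dx=o(T),\qquad T\to\infty,
\end{equation}
then $u=0$. Consequently, if $A,V,\rho$ are changed arbitrarily on a bounded set, keeping all assumptions except periodicity, then the resulting operator has no eigenvalue in the interior of any band of $\mathsf H$.
\end{thm}

We add some comments. Case (b) occurs for $-\Delta$ at $\lambda=0$. In \eqref{eq:small} one cannot replace $o(T)$ by $O(T)$; see \eqref{eq:herglotz}. Band endpoints must be excluded from Theorem~\ref{thm:rellich}, as the harmonic function $\re(x_1+ix_2)^{-2}$ shows.

For the crystals of \cite{HL}, the overlap of bands proved there implies that no bounded defect traps a TE wave at any positive frequency in the chosen range. The theorem concerns one polarization at a time: a TM mode in a TM gap may well lie in the TE spectrum. Theorem~\ref{thm:contour} shows in addition that an isofrequency contour never contains a straight segment, so self-collimation is never exact. The proofs need real coefficients and two dimensions.

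Two ideas come from other problems. Division of a solution by a positive function adapted to its nodal set, and the perforation argument in the appendix, are due to Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN}. The fact that a scalar measurable conductivity is invisible on the exponential scale goes back to Astala and P\"aiv\"arinta \cite{AP}; Lemma~\ref{lem:max} is a local version of it. The deduction of Theorem~\ref{thm:rellich} from irreducibility follows the scheme of \cite{KV} and uses an argument of Agmon and H\"ormander \cite{AH}.

\subsubsection*{Organization of the paper}

Section~\ref{sec:pre} collects tools for planar elliptic equations. Section~\ref{sec:ev} determines the shape of strongly evanescent waves and proves Theorem~\ref{thm:two}\,(i). Section~\ref{sec:fermi} contains the proofs of Theorems~\ref{thm:two}\,(ii), \ref{thm:irr} and \ref{thm:contour}. Theorem~\ref{thm:rellich} is proved in Section~\ref{sec:def}. Appendix~\ref{app} excludes superexponential decay.

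\section{Elliptic equations with measurable coefficients in the plane}\label{sec:pre}

We use freely the Caccioppoli inequality, local boundedness of subsolutions, H\"older estimates, the maximum principle and Harnack's inequality \cite[Ch.~8]{GT}. Solutions are taken continuous. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Floquet--Bloch theory}

For $\zeta\in\C^2$ consider
\[
L(\zeta):=e^{-\zeta\cdot x}Le^{\zeta\cdot x}\colon H^1(\R^2/\Lambda)\to H^{-1}(\R^2/\Lambda).
\]
This is a polynomial family of Fredholm operators of index zero. Its kernel is $e^{-\zeta\cdot x}\cB_\lambda(z)$, where $z_j=e^{\zeta\cdot\sfa_j}$. We use $\zeta$ as a local coordinate on $(\C^*)^2$, so that $\Log z=\re\zeta$. All pairings are bilinear, and the transpose of $L(\zeta)$ is $L(-\zeta)$. For real $\lambda$ the set $\cF_\lambda$ is therefore invariant under $z\mapsto\bar z$ and $z\mapsto1/z$, taken componentwise.

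Near a given point choose a finite rank operator $P$ such that $L(\zeta)+P$ is invertible, and put
\[
D:=\det\big(1-(L(\zeta)+P)^{-1}P\big).
\]
This \emph{local determinant} is holomorphic in $\zeta$, in $\lambda$, and in any parameter that enters $V$ linearly. It vanishes exactly where $L(\zeta)$ is not invertible, and $DL(\zeta)^{-1}$ extends holomorphically. Another choice of $P$ multiplies $D$ by a zero-free holomorphic function.

At a point where the kernel has dimension $d$, one can take $P$ of rank $d$, and $D$ vanishes to order at least $d$. If $d=1$ and $\sfp,\sfp^*$ span the kernels of $L(\zeta)$ and $L(-\zeta)$, the rank one inversion formula gives at that point
\begin{equation}\label{eq:simple}
dD=\kappa\,\langle(dL(\zeta))\sfp,\sfp^*\rangle,\qquad
DL(\zeta)^{-1}=\kappa\,\langle\,\cdot\,,\sfp^*\rangle\sfp,\qquad \kappa\neq0 .
\end{equation}

\subsection{Quasiconformal maps}

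A map $F\in H^1_{\rm loc}$ with values in $\C$ is \emph{$K$-quasiregular} if its Jacobi matrix satisfies $\|F'\|^2\le K\det F'$. It is \emph{$K$-quasiconformal} if it is also a homeomorphism. We use the following facts from \cite[Chs.~3 and 5]{AIM}.

\begin{enumerate}
\item[(Q1)] If $\|\mu\|_\infty<1$, then $\bar\partial\chi=\mu\,\partial\chi$ has a quasiconformal solution $\chi\colon\C\to\C$, unique up to a complex affine map. Every local $H^1$ solution is a holomorphic function of $\chi$. In particular, every quasiregular map factorizes in this way.
\item[(Q2)] The $K$-quasiconformal maps of $\C$ that fix two given points form a compact family of homeomorphisms. A $K$-quasiconformal map of $\C$ and its inverse are $O(|x|^K)$ at infinity, preserve $H^1_{\rm loc}$ under composition, and have Jacobians in $L^p_{\rm loc}$ for some $p>1$.
\item[(Q3)] Locally bounded families of $K$-quasiregular maps are normal, and their limits are $K$-quasiregular. Zeros of a nonconstant quasiregular map are isolated and have positive index, so the argument principle and Hurwitz's theorem hold.
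\end{enumerate}
By uniqueness in (Q1), if $\mu$ has period $\sfa$, then $\chi(x+\sfa)-\chi(x)$ is constant.

Let $\gamma$ be a scalar function bounded between positive constants, and let $f$ be a real solution of $\dv(\gamma\nabla f)=0$ in a simply connected domain. Regard gradients as complex numbers. Then $f$ has a \emph{conjugate} $\tilde f$, defined up to a constant by $\nabla\tilde f=i\gamma\nabla f$. The map $F=f+i\tilde f$ satisfies
\begin{equation}\label{eq:beltrami}
\bar\partial F=\nu\,\overline{\partial F},\qquad \nu=\frac{1-\gamma}{1+\gamma},
\end{equation}
so it is quasiregular. Since $\dv(\gamma^{-1}\nabla\tilde f)=0$, local boundedness together with the Poincar\'e and Caccioppoli inequalities gives
\begin{equation}\label{eq:osc}
\osc_{B_s(x)}F\le C\sup_{B_{2s}(x)}|f|,
\end{equation}
where $C$ depends only on the bounds for $\gamma$.

Periodic isothermal coordinates \cite{SS} are given by a quasiconformal map $\Phi$ which is the sum of an invertible linear map and a $\Lambda$-periodic map. The substitution $u\mapsto u\circ\Phi^{-1}$ turns \eqref{eq:main} into
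\begin{equation}\label{eq:iso}
-\dv(\sigma\nabla u)+qu=0,\qquad [q]:=\sup_x\|q\|_{L^p(B_1(x))}\le M .
\end{equation}
Here $\sigma=\sqrt{\det A}\circ\Phi^{-1}$ is scalar, $q$ is $(V-\lambda\rho)\circ\Phi^{-1}$ times the Jacobian of $\Phi^{-1}$, and $p\in(1,2]$. The coefficients are periodic with respect to a new lattice. Multipliers are unchanged, and $\Log$ changes by an invertible linear map. We work with \eqref{eq:iso} in the next subsection, in Section~\ref{sec:ev} and in the appendix.

\subsection{Removing the potential}

Periodicity is not needed in this subsection. The next lemma adapts a device from \cite{LMNN}.

\begin{lem}\label{lem:phi}
There is $\delta>0$, depending only on $p$, $M$ and the bounds for $\sigma$, with the following property. Let $\Omega\subset\R^2$ be open, and suppose that
\begin{equation}\label{eq:poin}
\|w\|_{L^2}\le\delta\|\nabla w\|_{L^2}\qquad\text{for all }w\in C_c^\infty(\Omega).
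\end{equation}
Then there is $\varphi\in H^1_{\rm loc}(\R^2)$ with $\frac12\le\varphi\le\frac32$ which solves \eqref{eq:iso} in $\Omega$. Its $H^1$ norms on unit discs are bounded in terms of the same data. If $\Omega,\sigma,q$ have a common period, $\varphi$ can be chosen with this period.

Moreover, let $u$ be a real solution of \eqref{eq:iso} in an open set $G$, vanishing on $G\setminus\Omega$. Then $f=u/\varphi$ solves $\dv(\sigma\varphi^2\nabla f)=0$ in $G$.
\end{lem}

\begin{proof}
First let $\Omega$ be bounded and $\delta\le1$. Let $w=\mathsf Tg\in H_0^1(\Omega)$ solve $-\dv(\sigma\nabla w)=g$, and extend it by zero. We claim that
\begin{equation}\label{eq:torsion}
\|w\|_\infty+\sup_y\|\nabla w\|_{L^2(B_\delta(y))}\le C\delta^{2-2/p}[g].
\end{equation}
By scaling and linearity we may assume $\delta=1$ and $g\ge0$. For $\eta=e^{-b|x-y|}$ we have
\[
\int\sigma|\nabla(\eta w)|^2=\int\sigma|\nabla\eta|^2w^2+\int g\eta^2w
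\le Cb^2\|\eta w\|_{L^2}^2+C\|\eta g\|_{L^p}\|\eta w\|_{H^1}.
\]
For a small fixed $b>0$, \eqref{eq:poin} yields $\|\eta w\|_{H^1}\le C[g]$. The function $w\ge0$ satisfies $-\dv(\sigma\nabla w)\le g$ in the whole plane, so local boundedness proves \eqref{eq:torsion}.

Choose $\delta$ with $C\delta^{2-2/p}M\le\frac13$. Then $w\mapsto-\mathsf T(q(1+w))$ is a contraction of the ball $\|w\|_\infty\le\frac12$. Its fixed point gives $\varphi=1+w$. For unbounded $\Omega$ take a weak limit along an exhaustion. To obtain a periodic $\varphi$, take a weak limit of averages of translates.

Finally, let $\eta\in C_c^\infty(G)$. The function $\eta u\in H^1$ is continuous and vanishes outside $\Omega$, so it belongs to $H_0^1(\Omega)$. Test the equation for $\varphi$ with $\eta u$ and the equation for $u$ with $\eta\varphi$. The difference is
$\int\sigma(\varphi\nabla u-u\nabla\varphi)\cdot\nabla\eta=0$, which is the equation for $f$.
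\end{proof}

For $0<\theta\le1$ call a closed set $Z$ \emph{$(r,\theta)$-thick} if every $x\in\R^2$ is within distance $r$ of a point $y$ such that $Z$ meets all circles $\partial B_s(y)$ with $0<s\le\theta r$.

\begin{lem}\label{lem:thick}
If $Z$ is $(r,\theta)$-thick, then $\|w\|_{L^2}\le C_\theta r\|\nabla w\|_{L^2}$ for all $w\in C_c^\infty(\R^2\setminus Z)$.
\end{lem}

\begin{proof}
Let $x,y$ be as in the definition. The one-dimensional Poincar\'e inequality on each circle gives $\int w^2\le Cr^2\int|\nabla w|^2$, with both integrals over $B_{\theta r}(y)$. The Poincar\'e inequality on a disc extends this to $B_{2r}(x)$, with a constant depending on $\theta$. Now integrate in $x$.
\end{proof}

Fix $r_0>0$ so small that \eqref{eq:poin} holds for discs of radius $2r_0$ and for complements of $(r_0,1)$-thick sets. Applying Lemma~\ref{lem:phi} on such discs gives three facts about a real solution $u$.
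\begin{itemize}
\item If $u(y)=0$, $s\le r_0$, and $\overline{B_s(y)}$ lies in the domain of $u$, then $u$ has a zero on $\partial B_s(y)$. This follows from the maximum principle for $u/\varphi$.
\item Harnack's inequality holds for $|u|$ where $u$ has no zeros.
\item If $u$ vanishes on an open subset of a connected domain, then $u\equiv0$, by (Q1).
\end{itemize}
By isothermal coordinates, this unique continuation property also holds for \eqref{eq:main}, with or without periodicity.

\subsection{Superexponential decay}

The proof of the next theorem is given in Appendix~\ref{app}.

\begin{thm}\label{thm:landis}
Let $\lambda\in\R$, and let $u$ solve \eqref{eq:main} outside a closed disc. If $u(x)=O(e^{-t|x|})$ at infinity for every $t$, then $u=0$.
\end{thm}

For compactly supported $f\in H^{-1}(\R^2)$ define the Floquet transform $\hat f(\zeta)\in H^{-1}(\R^2/\Lambda)$ by $\langle\hat f(\zeta),\sfp\rangle=\langle f,e^{-\zeta\cdot x}\sfp\rangle$. It is entire in $\zeta$.

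\begin{cor}\label{cor:compact}
Let $\lambda\in\R$, and let $f\in H^{-1}$ be supported in a closed disc. If $L(\zeta)^{-1}\hat f(\zeta)$ extends to an entire function $G(\zeta)$, then $f=Lw$ with $w\in H^1$ supported in the same disc. Moreover, $\cF_\lambda\ne\emptyset$.
\end{cor}

\begin{proof}
The function $e^{\zeta\cdot x}G(\zeta)$, $\zeta=\tau+ik$, is periodic in $k$ with respect to the dual lattice. Let $w$ be its mean over $k$. By Cauchy's theorem $w$ does not depend on $\tau$, and Floquet inversion gives $Lw=f$. For every $\tau$, the $L^2$ norms of $e^{-\tau\cdot x}w$ on the period cells are bounded. Local boundedness and Theorem~\ref{thm:landis} show that $w=0$ outside the disc.

If $\cF_\lambda$ were empty, this would apply to the indicator function $f$ of a small disc. There is a positive solution $\varphi$ on a larger disc, and we would get $\int f\varphi=\langle Lw,\varphi\rangle=0$, which is false.
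\end{proof}

\section{Analysis of strongly evanescent waves}\label{sec:ev}

In this section we show that a real wave with large decay vector has the same nodal picture as $e^{x_1}\cos x_2$. We work with \eqref{eq:iso}, where $\sigma,p,M$ are fixed, and we denote the new lattice again by $\Lambda$.

Let $\cW_\tau$ be the set of nonzero real functions which are sums of at most four Bloch waves with $\Log z=\tau$. For $u\in\cW_\tau$ we always write
\[
v:=e^{-\tau\cdot x}u .
\]
Then $v$ is bounded, and $m\mapsto v(x+m)$ is a combination of at most four unitary characters of $\Lambda$. Hence, for each $\epsilon>0$, the set
\begin{equation}\label{eq:ap}
\Lambda_\epsilon:=\{m\in\Lambda:\|v(\cdot+m)-v\|_\infty<\epsilon\}
\end{equation}
is relatively dense: it meets every disc of some fixed radius.

There is also a constant $N$, depending only on $\Lambda$, such that
\begin{equation}\label{eq:turan}
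|v(x)|\le N(1+|x-y|)^6\sup_{B_N(y)}|v|\qquad\text{for all }x,y .
\end{equation}
Indeed, a sequence $P(n)=\sum_{l=1}^4c_l\xi_l^n$ with $|\xi_l|=1$ is annihilated by $\prod_l(\mathsf S-\xi_l)$, where $\mathsf S$ is the shift. If $(\mathsf S-\xi_l)P=P_1$, then $|P(n)|\le|P(0)|+|n|\max_{|j|\le|n|}|P_1(j)|$. Three such steps give $|P(n)|\le C(1+|n|)^3\max_{0\le j\le3}|P(j)|$ with an absolute constant. Applying this in both lattice directions proves \eqref{eq:turan}.

\subsection{Density of the nodal set}

In the next two proofs $\tau_n=t_ne_n$, where $t_n\to\infty$ and the unit vectors $e_n$ converge to a unit vector $e_*$.

\begin{lem}\label{lem:max}
Let $B$ be a disc with centre $x_0$. Let $F_n$ solve \eqref{eq:beltrami} in $B$ with coefficients $\nu_n$ that converge almost everywhere and satisfy $\sup_n\|\nu_n\|_\infty<1$. Assume that
\[
|F_n(x)|\le e^{\tau_n\cdot x+o(t_n)}\ \text{ uniformly in }B,\qquad
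|F_n(x_n)|\ge e^{\tau_n\cdot x_n-o(t_n)}
\]
for some points $x_n\to x_0$. Then $t_n^{-1}\log|F_n|\to e_*\cdot x$ in measure on $B$.
\end{lem}

\begin{proof}
Away from the zeros write $F_n=\exp(t_n\alpha_n+i\vartheta_n)$ with real $\alpha_n,\vartheta_n$. Both $\nabla\vartheta_n$ and $\omega_n:=e^{-2i\vartheta_n}$ are single-valued. Since $\nabla=2\bar\partial$, equation \eqref{eq:beltrami} becomes
\begin{equation}\label{eq:phase}
-it_n^{-1}\nabla\vartheta_n=\beta_n\nabla\alpha_n,\qquad
\beta_n:=\frac{1-\nu_n\omega_n}{1+\nu_n\omega_n}.
\end{equation}
We have $\re\beta_n\ge c$ and $|\beta_n|\le C$, so multiplication by $\beta_n$ is a uniformly elliptic matrix. The left side of \eqref{eq:phase} is divergence free. Thus $\dv(\beta_n\nabla\alpha_n)=0$ away from the zeros.

Let $\Psi$ be smooth, convex and constant near $-\infty$, with $\Psi(s)=s$ for $s\ge\inf_Be_*\cdot x-1$. The functions $h_n=\Psi(\alpha_n)$ are constant near the zeros of $F_n$. They are uniformly bounded and satisfy
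\begin{equation}\label{eq:sub}
\dv(\beta_n\nabla h_n)\ge0\quad\text{in }B .
\end{equation}
By Caccioppoli's inequality they are bounded in $H^1_{\rm loc}$. The same argument with a lower truncation level shows that $\Psi''(\alpha_n)\nabla\alpha_n$ is bounded in $L^2_{\rm loc}$. Along a subsequence, $h_n\to h$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$.

Expanding $\beta_n^{-1}-1$ in a geometric series and using \eqref{eq:phase}, we obtain
\[
\nabla h_n-\beta_n\nabla h_n=\sum_{j\ge1}\nu_n^jX_{n,j},\qquad
X_{n,j}:=\frac{\Psi'(\alpha_n)}{jt_n}\nabla(\omega_n^j),\qquad |X_{n,j}|\le C|\nabla h_n| .
\]
For fixed $j$,
\[
X_{n,j}=\nabla\Big(\frac{\Psi'(\alpha_n)\omega_n^j}{jt_n}\Big)-\frac{\omega_n^j}{jt_n}\Psi''(\alpha_n)\nabla\alpha_n
\]
tends to zero in distributions, hence weakly in $L^2_{\rm loc}$. The factors $\nu_n^j$ converge almost everywhere and decay geometrically in $j$, uniformly in $n$. So the whole sum tends weakly to zero, and \eqref{eq:sub} gives $\Delta h\ge0$.

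Take the subharmonic representative of $h$. It satisfies $h\le e_*\cdot x$. Suppose that $h(x_0)<e_*\cdot x_0$. Then $h\le b<e_*\cdot x_0$ near $x_0$ for some $b$. The subsolutions $(h_n-b)_+$ tend to zero in $L^2$ near $x_0$, hence uniformly on a smaller disc. This contradicts $h_n(x_n)\to e_*\cdot x_0$.

Thus $h(x_0)=e_*\cdot x_0$, and the maximum principle gives $h\equiv e_*\cdot x$. This holds for every subsequential limit, so the assertion follows from the choice of $\Psi$.
\end{proof}

\begin{prop}\label{prop:dense}
There is $R=R(\Lambda,\sigma,p,M)>0$ such that, for $|\tau|>R$, every $u\in\cW_\tau$ has a zero in every disc of radius $r_0$.
\end{prop}

\begin{proof}
Otherwise there are potentials $q_n$, vectors $\tau_n$ as above, and solutions $u_n\in\cW_{\tau_n}$ without zeros in discs $B_{r_0}(y_n)$. After lattice translations and passage to a subsequence, $y_n\to y$. Normalize so that $\sup_{B_N(y_n)}|v_n|=1$. By \eqref{eq:turan} the $v_n$ are locally uniformly bounded. After passage to a further subsequence, the set
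\[
E:=\Big\{x:\ t_n^{-1}\log\sup_{B_s(x)}|v_n|\to0\ \text{ for every }s>0\Big\}
\]
is nonempty.

Let $x_0\in E$ and $B=B_{r_0}(x_0)$. We claim that $B\subset E$. If $x'\in B\setminus E$, there is a disc $B_{2s}(x')\subset B$ on which $|v_n|\le e^{-2st_n}$ along a subsequence. Along this subsequence,
\begin{equation}\label{eq:dip}
\sup_{B_{2s}(x')}|u_n|\le e^{\tau_n\cdot x'} .
\end{equation}
Take $\varphi_n$ from Lemma~\ref{lem:phi} for $\Omega=B_{2r_0}(x_0)$. By the $H^1$ bound we may assume that $\varphi_n$ converges almost everywhere. Put $f_n=u_n/\varphi_n$ and $F_n=f_n+i\tilde f_n$, with the conjugate normalized to vanish at $x_0-r_0e_n$.

On the segment from this point to any $x\in B$, the linear function defined by $\tau_n$ is at most $\tau_n\cdot x$. Cover the segment by $O(t_n)$ discs of radius $1/t_n$ and use \eqref{eq:osc}. This gives $|F_n(x)|\le Ct_ne^{\tau_n\cdot x}$ in $B$. Since $x_0\in E$, Lemma~\ref{lem:max} applies. It provides two sequences of points in $B_s(x')$ along which $t_n^{-1}\log|F_n|$ tends to $e_*\cdot x'$ and to $e_*\cdot x'+s/2$, respectively. But \eqref{eq:osc} and \eqref{eq:dip} bound the oscillation of $F_n$ on $B_s(x')$ by $Ce^{\tau_n\cdot x'}$. This contradiction proves the claim.

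It follows that $E=\R^2$. On the other hand, Harnack's inequality gives $\sup|u_n|\le C\inf|u_n|$ on $B_{r_0/2}(y)$. Together these facts force $e_*\cdot x$ to be constant on that disc, which is impossible.
\end{proof}

\subsection{A normal form}

From now on $|\tau|>R$. Let $u\in\cW_\tau$. By Proposition~\ref{prop:dense} its nodal set is $(r_0,1)$-thick. Lemma~\ref{lem:phi} with $\Omega=\{u\ne0\}$ gives a function $f=u/\varphi$ which solves $\dv(\sigma\varphi^2\nabla f)=0$ in the whole plane.

By \eqref{eq:osc}, the oscillation of $\tilde f$ on $B_{1/|\tau|}(x)$ is at most $C\|v\|_\infty e^{\tau\cdot x}$. Summing a geometric series shows that $\tilde f$ has a limit along each ray of direction $-\tau$. The limit is the same for all such rays, since two of them stay a bounded distance apart. We normalize it to be zero, and obtain $|\tilde f|\le C\|v\|_\infty e^{\tau\cdot x}$. Hence there are constants $K$ and $C_0$, depending only on $\sigma$, for which $f+i\tilde f$ satisfies the following definition.

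\begin{dfn}
A \emph{companion} of $u\in\cW_\tau$ is a $K$-quasiregular map $F\colon\C\to\C$ such that $|F|\le C_0\|v\|_\infty e^{\tau\cdot x}$ and $u=\varphi\re F$ for some function $\varphi$ with values in $[\frac12,\frac32]$.
\end{dfn}

Companions are nonconstant. By (Q3) they have the following compactness property.

\begin{enumerate}
\item[(C)] Let $F_n$ be companions of $u_n\in\cW_{\tau_n}$, and let $u\in\cW_\tau$. If $\tau_n\to\tau$ and $\|v_n-v\|_\infty\to0$, then a subsequence of $F_n$ converges locally uniformly to a companion of $u$. If $F_n$ has no zeros in $B_n(0)$, the limit has no zeros.
\end{enumerate}

\begin{prop}\label{prop:normal}
Every $u\in\cW_\tau$ has a zero-free companion. Every zero-free companion has the form $e^\chi$, where $\chi\colon\C\to\C$ is $K$-quasiconformal and $\re\chi-\tau\cdot x$ is bounded.
\end{prop}

\begin{proof}
Let $F$ be a companion, and put $F_y:=e^{-\tau\cdot y}F(y+\cdot)$ for $y\in\R^2$. These maps are bounded by $Ce^{\tau\cdot x}$, so they form a normal family. By \eqref{eq:ap}, the supremum of $|v|$ over every disc of some fixed radius is bounded below by a positive constant. Hence no limit of the family vanishes identically, and therefore no limit is constant.

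\emph{Step 1: the zeros of $F$ have density zero.}
Every limit of the family has isolated zeros. By compactness there is $c>0$ such that, for each $y$, we have $|F_y|\ge c$ on a circle $|x|=s(y)$ with $s(y)\in[1,2]$. By equicontinuity, the increment of $\arg F$ along any arc of $\partial B_{s(y)}(y)$ is bounded independently of $y$.

The union of the discs $B_{s(y)}(y)$ over $y\in\Z^2\cap[-n,n]^2$ contains the square $[-n,n]^2$. Its boundary consists of $O(n)$ such arcs, because only $O(n)$ circles contribute and each meets a bounded number of others. By the argument principle, $F$ has $O(n)$ zeros in the square.

\emph{Step 2: removal of the zeros.}
For each $j$, the lattice points within distance $j$ of a zero of $F$ have density zero, whereas $\Lambda_{1/j}$ has positive lower density. Choose $m_j\in\Lambda_{1/j}$ such that $F_{m_j}$ has no zeros in $B_j(0)$. The map $F_{m_j}$ is a companion of $e^{\tau\cdot x}v(x+m_j)$. Property (C) now yields a zero-free companion of $u$.

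\emph{Step 3: the logarithm is a homeomorphism.}
Let $F=e^\chi$ be any zero-free companion. Then $\chi$ is $K$-quasiregular. By Hurwitz's theorem all limits of the $F_y$ are zero-free, so $\inf_y|F_y(0)|>0$. Thus $\re\chi-\tau\cdot x$ is bounded.

Write $\chi=g\circ\chi_0$ with $g$ entire and $\chi_0$ quasiconformal. By (Q2), $\re g$ has polynomial growth, so $g$ is a polynomial of some degree $d\ge1$. For large $b$ the set $\{\re\chi>b\}$ has $d$ components, and $\re\chi$ is unbounded on each of them. Each component therefore meets the half-plane $\{\tau\cdot x>b+C\}$, which for large $C$ is contained in $\{\re\chi>b\}$. Hence $d=1$.
\end{proof}

So $\chi$ maps the nodal set of $u$ onto the union of the lines $\ell_j=\R+i\pi(j+\frac12)$, $j\in\Z$. The companion need not be unique, but the labelling of the nodal lines essentially is.

\begin{lem}\label{lem:unique}
Let $e^\chi$ and $e^{\chi'}$ be zero-free companions of $u\in\cW_\tau$. There is $l\in\Z$ such that $\im\chi'-\im\chi-2\pi l$ vanishes on the nodal set of $u$ and has modulus at most $\pi$ everywhere.
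\end{lem}

\begin{proof}
The orientation preserving homeomorphism $\chi'\circ\chi^{-1}$ permutes the lines $\ell_j$. It changes real parts by a bounded amount, so it preserves the direction of each line. It therefore maps the half-plane above a line onto the half-plane above its image. Hence the permutation is a shift of $\Z$, and the strips between the lines are shifted accordingly. The shift is even, because $\cos\im\chi$ and $\cos\im\chi'$ both have the sign of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}\,(i)]
Suppose that the sum of the dimensions is at least three for some $|\tau|>R$. Complex conjugation maps $\cB_\lambda(z)$ onto $\cB_\lambda(\bar z)$. We can therefore choose three or four independent Bloch waves with $\Log z=\tau$ which form a set invariant under conjugation. The real elements of their span form a real space of dimension at least three. It contains a plane $X$ of functions that vanish at the origin, and $X\setminus\{0\}\subset\cW_\tau$.

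If $F$ is a zero-free companion of $u\in X\setminus\{0\}$, then $F(0)$ is purely imaginary and nonzero. By Lemma~\ref{lem:unique}, the sign of $\im F(0)$ depends only on $u$. By (C) it depends continuously on $u$. It is odd, because $-F$ is a companion of $-u$. But the connected set $X\setminus\{0\}$ carries no continuous odd function with values $\pm1$.
\end{proof}

The normal form also restricts the waves with real multipliers.

\begin{prop}\label{prop:real}
Every connected subset of
\[
\mathcal R:=\{\Log z:\ z\in\cF_\lambda\cap\R^2,\ |\Log z|>R\}
\]
is bounded.
\end{prop}

\begin{proof}
For $\tau\in\mathcal R$ let $X_\tau$ be the space of real solutions for which $v$ is $2\Lambda$-periodic. It is nontrivial. Its nonzero elements lie in $\cW_\tau$, as one sees by decomposing them according to the four characters of $\Lambda/2\Lambda$.

Let $e^\chi$ be a zero-free companion of $u\in X_\tau\setminus\{0\}$. For $m\in2\Lambda$, the map $\exp(\chi(\cdot+m)-\tau\cdot m)$ is another one. By Lemma~\ref{lem:unique} there is an integer $l(m)$ such that
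\begin{equation}\label{eq:rot}
\im\chi(x+m)-\im\chi(x)=2\pi l(m)\qquad\text{whenever }u(x)=0 .
\end{equation}
The nodal set is $2\Lambda$-periodic, so $l$ is additive, and by the same lemma it is independent of $\chi$. Write $2\pi l(m)=k\cdot m$. The vector $k$ belongs to a fixed lattice.

Lemma~\ref{lem:unique} also shows that $\chi(x)-\tau\cdot x-ik\cdot x$ is bounded. The linear map $x\mapsto\tau\cdot x+ik\cdot x$ is thus the limit of $\chi(nx)/n$, so it is $K$-quasiregular. This gives $|\tau|^2\le K|\tau||k|$, that is,
\begin{equation}\label{eq:tk}
|\tau|\le K|k| .
\end{equation}

By (C) and \eqref{eq:rot}, evaluated at $x=\chi^{-1}(i\pi/2)$, the vector $k$ depends continuously on $(\tau,v)$. It does not change when $u$ is multiplied by a nonzero real number. The projective space of $X_\tau$ is connected, so $k=k(\tau)$. If $\tau_n\to\tau$ in $\mathcal R$, the H\"older estimates give normalized elements of $X_{\tau_n}$ whose periodic factors converge uniformly along a subsequence. Hence $k(\tau)$ is continuous, and so it is constant on connected subsets of $\mathcal R$. The claim follows from \eqref{eq:tk}.
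\end{proof}

\section{Analysis of the Fermi curve}\label{sec:fermi}

We return to the original coordinates, fix $\lambda\in\R$, and write $\cF=\cF_\lambda$. We take $R$ so large that Theorem~\ref{thm:two}\,(i) and Proposition~\ref{prop:real} hold in these coordinates. The set $\cF$ is locally the zero set of $D$. It is nonempty by Corollary~\ref{cor:compact}, and it is not all of $(\C^*)^2$ by Theorem~\ref{thm:two}\,(i). So it is a complex curve.

Call a point $z$ \emph{remote} if $|\Log z|>R$. By Theorem~\ref{thm:two}\,(i),
\begin{equation}\label{eq:fibre}
\cF\cap\Log^{-1}(\Log z)=\{z,\bar z\}\qquad\text{for every remote non-real }z\in\cF .
\end{equation}
In particular, $\Log$ is injective on $\cF$ near such a point.

We need three standard facts about a nonempty closed complex curve $X\subset(\C^*)^2$ and its \emph{amoeba} $\Log X$.
\begin{itemize}
\item The amoeba is closed, because $\Log$ is proper.
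\item The components of its complement are convex. Indeed, the lift of $X$ to $\C^2$ is the zero set of an entire function, and Bochner's tube theorem \cite[\S2.5]{Ho} applies to the reciprocal of that function.
\item The remote part of $X$ is nonempty, and each of its components has unbounded image under $\Log$. Indeed, the strictly plurisubharmonic function $|\Log z|^2$ has no local maximum on $X$.
\end{itemize}

\begin{lem}\label{lem:boundary}
Let $\cA=\Log\cF$. Every connected subset of $\partial\cA\cap\{|\tau|>R\}$ is bounded.
\end{lem}

\begin{proof}
Let $z\in\cF$ be remote and non-real. A local branch of $\cF$ at $z$ is a topological disc on which $\Log$ is injective. By invariance of domain, $\Log z$ is an interior point of $\cA$. Hence $\partial\cA\cap\{|\tau|>R\}\subset\mathcal R$, and Proposition~\ref{prop:real} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}\,(ii)]
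A component of $\R^2\setminus\cA$ is an open convex set different from $\R^2$. If it were unbounded, its boundary would contain an unbounded arc in $\{|\tau|>R\}$. This contradicts Lemma~\ref{lem:boundary}.
\end{proof}

\begin{prop}\label{prop:realirr}
If $X$ is an irreducible component of $\cF$, then $\cF=X\cup\overline X$, where the bar denotes complex conjugation.
\end{prop}

\begin{proof}
Put $X_1=X\cup\overline X$, and suppose that the union $X_2$ of the other components is nonempty. Both curves are invariant under conjugation, and $X_1\cap X_2$ is countable. Write $\cA_j=\Log X_j$.

We first show that $\cA_1$ and $\cA_2$ do not meet in $\{|\tau|>R\}$. Consider a remote point $w\in X_1$ and $t\in\T^2$ with $tw\in X_2$. By \eqref{eq:fibre}, either $w$ and $tw$ are both real, or $tw\in\{w,\bar w\}$. In the second case $w\in X_1\cap X_2$. Consequently $t$ belongs to a fixed countable set, and $w\in\R^2\cup(X_1\cap X_2)$.

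Suppose that such a pair $(w_0,t_0)$ exists. Parametrize a branch of $X_1$ at $w_0$ by a holomorphic disc $w(\xi)$ with $w(0)=w_0$. Let $g$ be a local defining function of $X_2$ at $t_0w_0$. The disc is not contained in $\R^2\cup(X_1\cap X_2)$, so $g(t_0w(\xi))$ has an isolated zero at $\xi=0$. By Rouch\'e's theorem, $g(tw(\xi))$ has a nearby zero for every $t\in\T^2$ close to $t_0$. This contradicts countability.

Now $\cA_1$ contains an unbounded connected subset of $\{|\tau|>R\}$. This subset lies in a component $E$ of $\R^2\setminus\cA_2$. The set $E$ is convex, unbounded and different from $\R^2$. Hence $\partial E\subset\cA_2$ contains an unbounded arc in $\{|\tau|>R\}$. The points of this arc lie outside the closed set $\cA_1$ and are limits of points of $E$. They therefore belong to $\partial\cA$, which contradicts Lemma~\ref{lem:boundary}.
\end{proof}

Next we show that no component is multiple.

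\begin{prop}\label{prop:reduced}
The points of $\cF$ at which $\nabla_\zeta D=0$ form a closed discrete set.
\end{prop}

\begin{proof}
It suffices to show that the generic vanishing order $\mu$ of $D$ along any component $X$ equals one. Enlarge $R$ so that Theorem~\ref{thm:two}\,(i) holds for all potentials $V+W$ with $W$ real, periodic and $\|W\|_\infty\le1$. Choose a remote non-real point $z_0\in X$ at which $\cF$ is smooth.

By Theorem~\ref{thm:two}\,(i), $\dim\cB_\lambda(z_0)=1$. Let $\sfp,\sfp^*$ be as in \eqref{eq:simple}. By unique continuation $\sfp\sfp^*\not\equiv0$, so there is such a $W$ with $\int_QW\sfp\sfp^*\ne0$. For the family $V+sW$, formula \eqref{eq:simple} gives $\partial_sD\ne0$ at $(z_0,0)$.

Near this point the equation $D=0$ can therefore be solved for $s$. The solution is a zero-free multiple of $D|_{s=0}$. In suitable holomorphic coordinates $(\xi,\eta)$ centred at $z_0$, the equation thus reads $s=\eta^\mu$. For small $s>0$, the Fermi curve of $V+sW$ contains $\mu$ disjoint discs $\{|\xi|\le\epsilon,\ \eta=\eta_j\}$, where $\eta_j^\mu=s$. They converge to the disc $\{|\xi|\le\epsilon,\ \eta=0\}$ as $s\to0$.

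The map $\Log$ is injective on the limit disc, so the image of its boundary has winding number $\pm1$ around $\Log z_0$. For small $s$, each of the $\mu$ discs hence contains a point above $\Log z_0$. These points and their conjugates are distinct. Theorem~\ref{thm:two}\,(i) gives $2\mu\le2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
Suppose that $\cF$ is reducible. By Proposition~\ref{prop:realirr}, $\cF=X\cup\overline X$ with $X\neq\overline X$. Let $\widehat X$ be the normalization of $X$, which is a connected Riemann surface. Let $\ell\colon\widehat X\to\R^2$ be the smooth proper map induced by $\Log$.

Choose a remote non-real smooth point of $X$ outside $\overline X$. The image under $\Log$ of a small neighbourhood of it is open. By \eqref{eq:fibre}, every point of this image has exactly one preimage under $\ell$. By Sard's theorem, $\deg\ell=\pm1$. In particular $\ell$ is onto, so $S_\lambda\ne\emptyset$.

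The antiholomorphic involution $\iota(z)=1/\bar z$ preserves $\cF$, and $\Log\circ\,\iota=-\Log$. If it preserved $X$, it would induce an orientation reversing homeomorphism of $\widehat X$. Since $\tau\mapsto-\tau$ preserves the orientation of $\R^2$, this would give $\deg\ell=-\deg\ell$. Hence $\iota$ interchanges $X$ and $\overline X$. It fixes $\T^2$ pointwise, so the compact set $S_\lambda$ lies in the discrete set $X\cap\overline X$. This proves (b).

It remains to treat the Bloch variety, which is a hypersurface. Let $Y$ be an irreducible component, and let $\widetilde Y$ be its preimage in the coordinates $(\zeta,\lambda)\in\C^3$. We claim that $Y$ has a nonempty slice at almost every real $\lambda$. Let $\Sigma=\{\lambda_j(0):j\ge1\}$. By Theorem~\ref{thm:two}\,(i), $Y$ is not of the form $(\C^*)^2\times\{\lambda\}$ with $\lambda\in\Sigma$. So there is $(\zeta',\lambda')\in\widetilde Y$ with $\lambda'\notin\Sigma$. Put
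\[
r(\lambda):=\inf\{|t|:(t\zeta',\lambda)\in\widetilde Y\},\qquad\lambda\in\C\setminus\Sigma .
\]
The complement of $\widetilde Y$ is pseudoconvex, so $-\log r$ is subharmonic \cite[\S2.6]{Ho}. It is finite at $\lambda'$. It is therefore finite outside a polar set, which proves the claim.

If there were two components, both would have nonempty slices at some real $\lambda$ for which $\cF_\lambda$ is irreducible. These slices are curves in $\cF_\lambda$, so both would equal $\cF_\lambda$. Then $D$ would vanish to at least second order on $\cF_\lambda$, contrary to Proposition~\ref{prop:reduced}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contour}]
Use the coordinates $\zeta=ik$. By Proposition~\ref{prop:reduced}, $\nabla_kD\ne0$ at all but finitely many points of $S_\lambda$. At such a point the kernel is one-dimensional, and we may take $\sfp^*=\bar\sfp$. So $\partial_\lambda D\ne0$ by \eqref{eq:simple}, and $\nabla\lambda_j=-\nabla_kD/\partial_\lambda D\ne0$.

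At these points the curvature vanishes exactly when
\[
D_{11}D_2^2-2D_{12}D_1D_2+D_{22}D_1^2=0,
\]
where subscripts denote derivatives in $k$. Suppose that this happens infinitely often. Then infinitely many such points accumulate on one local branch of $\cF$, so the identity holds on that branch. The branch is thus part of a complex line with infinitely many real points. Such a line has an equation $b\cdot k=b_0$ with $b\in\R^2\setminus\{0\}$ and $b_0\in\R$.

Since $S_\lambda$ is infinite, $\cF$ is irreducible. The harmonic function $b\cdot\Log$ vanishes on an open part of its normalization, hence everywhere. So $\cA$ lies in a line, which contradicts Theorem~\ref{thm:two}\,(ii).
\end{proof}

\section{Spectral analysis of crystals with local defects}\label{sec:def}

The idea is to show that a solution satisfying \eqref{eq:small} excites no propagating Bloch wave on some arc of the contour. By irreducibility it then excites no evanescent wave either.

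\begin{proof}[Proof of Theorem~\ref{thm:rellich}]
Multiply $u$ by a smooth cutoff to obtain $w\in H^1_{\rm loc}(\R^2)$ with $w=u$ near infinity. Then $f=Lw\in H^{-1}$ has compact support. By Caccioppoli's inequality, $\|w\|^2_{H^1(B_T(0))}=o(T)$.

\emph{Step 1.}
Since $S_\lambda$ is infinite, the proof of Theorem~\ref{thm:contour} gives an analytic arc $k(s)$ in $S_\lambda$ on which $\nabla_kD\ne0$. After shortening it and possibly relabelling the periods, we may use $s=k\cdot\sfa_1$ as the parameter. Let $\psi_s=e^{-ik(s)\cdot x}\sfp_s^*$ be nonzero Bloch waves depending continuously on $s$. For a test function $\theta$ on the parameter interval put $h=\int\theta(s)\psi_s\,ds$. Then $Lh=0$.

By Parseval's identity, the sum $\sum_{m_1}\|h\|^2_{H^1(Q+m_1\sfa_1+m_2\sfa_2)}$ is finite and independent of $m_2$. It is positive if $\theta\ne0$. Hence
\begin{equation}\label{eq:herglotz}
\|h\|^2_{H^1(B_T(0))}=O(T).
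\end{equation}
Let $\eta_T$ be a cutoff equal to one on $B_T(0)$, supported in $B_{2T}(0)$, with $|\nabla\eta_T|\le C/T$. For large $T$,
\[
\langle f,h\rangle=\langle Lw,\eta_Th\rangle-\langle Lh,\eta_Tw\rangle
=\int A\nabla\eta_T\cdot(h\nabla w-w\nabla h)=o(1).
\]
Since $\theta$ is arbitrary, $\langle\hat f(ik(s)),\sfp_s^*\rangle=\langle f,\psi_s\rangle=0$ on the arc.

\emph{Step 2.}
By \eqref{eq:simple}, the holomorphic function $DL(\zeta)^{-1}\hat f(\zeta)$ vanishes on the arc, and hence on an open piece of $\cF_\lambda$. Its vanishing does not depend on the choice of the local determinant or of the branch of $\zeta$. The smooth part of $\cF_\lambda$ is connected by Theorem~\ref{thm:irr}, so the function vanishes on all of $\cF_\lambda$.

By Proposition~\ref{prop:reduced}, $L(\zeta)^{-1}\hat f(\zeta)$ is then holomorphic outside a discrete set. By Hartogs' theorem it is entire. Corollary~\ref{cor:compact} gives a compactly supported $w_0$ with $Lw_0=f$.

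\emph{Step 3.}
The function $w_1=w-w_0$ solves $Lw_1=0$ in the whole plane. We show that it vanishes. Let $\phi\in C_c^\infty(\R^2)$ and $c_m=\int w_1(x)\phi(x-m)\,dx$ for $m\in\Lambda$. Then
\begin{equation}\label{eq:cm}
\sum_{|m|\le T}|c_m|^2=o(T),
\end{equation}
so $\Theta(k)=\sum_mc_me^{ik\cdot m}$ is a distribution on the torus.

Let $\theta(k)=\sum_m\theta_me^{-ik\cdot m}$ be smooth and supported away from $S_\lambda$. The function $\phi_\theta=\sum_m\theta_m\phi(\cdot-m)$ has Floquet transform $\theta(k)\hat\phi(ik)$. So $\phi_\theta=Lg$, where $g$ has the smooth transform $\theta(k)L(ik)^{-1}\hat\phi(ik)$. The $H^1$ norms of $g$ on the cells decay faster than any power. Hence $\sum_mc_m\theta_m=\langle Lg,w_1\rangle=0$, and $\Theta$ is supported in $S_\lambda$.

Let $\Theta_\epsilon$ be a mollification of $\Theta$ at scale $\epsilon$. Parseval's identity and \eqref{eq:cm} give $\|\Theta_\epsilon\|_{L^2}^2=o(1/\epsilon)$. The set $S_\lambda$ is compact and real analytic of dimension at most one, so it is a finite union of points and rectifiable arcs. The support of $\Theta_\epsilon$ therefore has area $O(\epsilon)$, and $\|\Theta_\epsilon\|_{L^1}\to0$. Thus $\Theta=0$ and $c_0=0$. As $\phi$ is arbitrary, $w_1=0$.

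We have shown that $u$ vanishes near infinity, so $u=0$ by unique continuation. An eigenfunction of a locally modified operator with eigenvalue $\lambda$ satisfies \eqref{eq:small}. It vanishes outside a disc, and hence everywhere by unique continuation for the modified equation.
\end{proof}

\appendix
\section{Absence of superexponentially decaying solutions}\label{app}

Here we prove Theorem~\ref{thm:landis}. We apply the perforation method of \cite{LMNN} on a cylinder. In the plane, a quasiconformal map with large dilatation can change distances by a power. On a cylinder it changes large distances only by a bounded factor, so no smallness of the dilatation is needed. For Schr\"odinger equations on cylinders compare \cite{FKr}.

\begin{proof}[Proof of Theorem~\ref{thm:landis}]
\emph{Step 1: reduction to a cylinder.}
We may assume that $u$ is real and solves \eqref{eq:iso} near infinity, and that $\sfa_2$ is vertical. For $n\ge1$, the sum $U_n=\sum_{j\in\Z}u(\cdot+jn\sfa_2)$ is a solution in a fixed right half-plane. It has period $n\sfa_2$, and it is $O(e^{-tx_1})$ for every $t$. Since $U_n\to u$ as $n\to\infty$, it suffices by unique continuation to show that each $U_n$ vanishes.

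After a dilation and a translation, $U=U_n$ is a solution on the part $x_1>0$ of the cylinder $\C/2\pi i\Z$.

\emph{Step 2: perforation.}
Let $K$ be a quasiregularity constant for \eqref{eq:beltrami} that is valid for all $\gamma=\sigma\varphi^2$ with $\frac12\le\varphi\le\frac32$. By compactness in (Q2) and scaling, there is $N=N(K)>1$ such that every $K$-quasiconformal map $\chi$ of $\C$ satisfies, for all $y$ and $r$,
\begin{equation}\label{eq:qs}
B_{10\varrho}(\chi(y))\subset\chi(B_{Nr}(y)),\qquad
\varrho:=\max_{|x-y|\le r}|\chi(x)-\chi(y)| .
\end{equation}
For small $r$, choose on the cylinder a maximal family of disjoint discs $B_{Nr}(y_j)$ contained in $\{x_1>1,\ U\ne0\}$. The family may be empty. Put
\[
Z:=\{x_1\le1\}\cup\{x_1>1,\ U=0\}\cup\bigcup_j\overline{B_r(y_j)} .
\]
By maximality and the first fact after Lemma~\ref{lem:thick}, the lift of $Z$ to the plane is $(2Nr,\frac1{2N})$-thick. Fix $r$ so small that its complement satisfies \eqref{eq:poin}. Lemma~\ref{lem:phi} gives a periodic $\varphi$ such that $f=U/\varphi$ solves $\dv(\sigma\varphi^2\nabla f)=0$ in
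\[
G:=\{x_1>1\}\setminus\bigcup_j\overline{B_r(y_j)} .
\]

\emph{Step 3: straightening.}
With $\nu$ as in \eqref{eq:beltrami}, put $\mu=\nu\,\overline{\partial f}/\partial f$ at the points of $G$ where $\nabla f\ne0$, and $\mu=0$ elsewhere. The locally defined maps $F=f+i\tilde f$ satisfy $\bar\partial F=\mu\,\partial F$, since $\partial F=(1+\gamma)\partial f$. Let $\chi$ be the solution from (Q1) that fixes $0$ and $2\pi i$. Then $\chi(x+2\pi i)=\chi(x)+2\pi i$. So $\chi$ is an orientation preserving homeomorphism of the cylinder that preserves each end. The function $g=f\circ\chi^{-1}$ is harmonic in $\chi(G)$.

All the maps $\chi(y+\cdot)-\chi(y)$ fix $0$ and $2\pi i$, so they lie in a compact family. This has two consequences. First, $|\chi(x)-\chi(y)|\le C(1+|x-y|)$, so $g(w)$ decays faster than every exponential as $\xi=\re w\to+\infty$. Second, the radii $\varrho_j$ given by \eqref{eq:qs} for $y=y_j$ satisfy $c\le\varrho_j\le C$.

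Put $w_j=\chi(y_j)$ and $\xi_j=\re w_j$. The discs $B_{10\varrho_j}(w_j)$ are disjoint, and $g$ is harmonic and zero-free for $\varrho_j<|w-w_j|<10\varrho_j$. By Harnack's inequality and the gradient estimate there are numbers $M_j>0$ such that
\begin{equation}\label{eq:ann}
cM_j\le|g|\le CM_j,\qquad|\nabla g|\le CM_j\qquad\text{for }2\varrho_j\le|w-w_j|\le8\varrho_j .
\end{equation}

\emph{Step 4: a weighted estimate.}
Let $\eta$ be a smooth function with bounded derivatives which vanishes on the discs $B_{2\varrho_j}(w_j)$ and equals one outside the discs $B_{3\varrho_j}(w_j)$. Choose $T$ with $\{\xi\ge T\}\subset\chi(\{x_1>1\})$. Let $\theta(\xi)$ be a smooth function that vanishes for $\xi\le T$ and equals one for $\xi\ge T+1$. Then $h=\theta\eta g$ is smooth on the cylinder. By interior estimates, it decays superexponentially together with its derivatives.

Let $t\in\frac12+\mathbb N$. The symbol of $e^{t\xi}\Delta e^{-t\xi}$ on the cylinder is $(is-t-n)(is-t+n)$, where $s\in\R$ and $n\in\Z$. Its modulus is at least $\frac14$. Therefore
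\begin{equation}\label{eq:carl}
\|e^{t\xi}h\|_{L^2}\le4\|e^{t\xi}\Delta h\|_{L^2}.
\end{equation}
Let $J$ be the set of those $j$ for which $B_{10\varrho_j}(w_j)\subset\{\xi>T+1\}$. The function $\Delta h$ is supported where $\theta$ or $\eta$ varies. By \eqref{eq:ann}, there is $T'$ independent of $t$ such that
\[
\|e^{t\xi}\Delta h\|_{L^2}^2\le Ce^{2tT'}+C\sum_{j\in J}M_j^2e^{2t(\xi_j+3\varrho_j)} .
\]
Integration over the discs $B_{\varrho_j}(w_j+6\varrho_j)$ gives, on the other hand,
\[
\|e^{t\xi}h\|_{L^2}^2\ge c\sum_{j\in J}M_j^2e^{2t(\xi_j+5\varrho_j)} .
\]
Since $\varrho_j\ge c$, for large $t$ the first sum is absorbed by the left side of \eqref{eq:carl}. We obtain $\|e^{t\xi}h\|_{L^2}\le Ce^{tT'}$. Letting $t\to\infty$ shows that $h=0$ for $\xi>T'$. So $U$ vanishes on an open set, and hence identically.
\end{proof}

\end{document}
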